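\documentclass[12pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1.25in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{main}{Theorem}
\newtheorem{maincor}[main]{Corollary}
\renewcommand{\themain}{\Alph{main}}
\renewcommand{\labelenumi}{(\alph{enumi})}
\numberwithin{equation}{section}

\newcommand{\ep}{\epsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\s}{\mathbb{S}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\HP}{\mathbb{HP}}
\newcommand{\GQ}{\Gamma_{\Q}}
\newcommand{\cA}{\mathcal{A}}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Hess}{Hess}

\title[Positive curvature and symmetry of rank five]{On the Euler characteristic in positive curvature with symmetry of rank five}
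\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A closed, simply connected, even-dimensional manifold with positive sectional curvature and an isometric action of a five-dimensional torus has the Euler characteristic, signature, and isotropy representations of a sphere or a complex or quaternionic projective space. If the fourth Betti number vanishes, only the sphere occurs. This replaces the logarithmic bound in a theorem of Amann and Kennard by a constant, and the constant is optimal.
\end{abstract}

\maketitle

The classical examples of closed, simply connected, even-dimensional manifolds with positive sectional curvature are the rank one symmetric spaces, Wallach's flag manifolds \cite{Wallach}, and Eschenburg's six-dimensional biquotient. Of these, only the spheres and the complex and quaternionic projective spaces carry an effective, isometric action of a five-dimensional torus. In the spirit of Grove's symmetry program (see \cite{Grove}), one may ask how closely an arbitrary positively curved manifold with this much symmetry must resemble them.

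Amann and Kennard \cite{AK2} proved that a positively curved $M^{2n}$ with $b_4(M)=0$ has the Euler characteristic and signature of a sphere if it admits an isometric torus action of rank at least $\log_{4/3}(2n)$. They asked for a similar calculation when $b_4(M)\neq0$, where the same rank was known to give a quasi-polynomial upper bound on $\chi(M)$ \cite{AK1}. Bounds independent of $n$ first appeared in work of Kennard, Wiemeler, and Wilking \cite{KWW1}. They determined the rational cohomology of each fixed-point component for actions of rank five, and deduced $\chi(M)>0$. Nienhaus \cite{Nienhaus} lowered the rank to four, and Nienhaus and Wulle \cite{NW} lowered it to three at the cost of one additional cohomology type. These results do not limit the number of components. Global conclusions in constant rank have required a further hypothesis, either that the odd Betti numbers vanish (rank seven in \cite{KWW1}, rank six in \cite{Nienhaus}) or that the isotropy groups near a fixed point have an odd number of components (rank nine in \cite{KWW2}).

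Our first theorem obtains the conclusions of \cite{AK2} in rank five, with no such hypothesis.

\begin{main}\label{thm:Euler}
Let $M^{2n}$ be a closed, simply connected, positively curved Riemannian manifold with $b_4(M)=0$. If a torus $T$ with $\dim T\geq5$ acts effectively by isometries on $M$, then the following hold:
\begin{enumerate}
\item $\chi(M)=2$.
\item The signature and all Pontryagin numbers of $M$ vanish.
\item $M^T$ is an even-dimensional rational sphere, possibly a pair of points.
\item For $g\in T$, the set $M^g$ is nonempty, and it is connected unless it consists of two points.
\end{enumerate}
\end{main}

This is a special case of the next theorem, which makes no assumption on $b_4(M)$ and answers the question of Amann and Kennard.

\begin{main}\label{thm:Model}
Let $M^{2n}$ be a closed, simply connected, positively curved Riemannian manifold on which a torus $T$ with $\dim T\geq5$ acts effectively by isometries. There is a linear action of $T$ on some $\bar M\in\{\s^{2n},\CP^n,\HP^{n/2}\}$ such that the following hold:
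\begin{enumerate}
\item $\chi(M)=\chi(\bar M)$ and $\sigma(M)=\pm\sigma(\bar M)$.
\item There is a bijection between the components of $M^T$ and $\bar M^T$ that preserves rational cohomology rings and isotropy representations.
\item For every closed subgroup $H\subseteq T$, there is a bijection between the components of $M^H$ and $\bar M^H$ that preserves dimensions and Euler characteristics.
\item If $\bar M$ is not a sphere, then $p_1(M)\neq0$ in $H^4(M;\Q)$.
\end{enumerate}
\end{main}

Both theorems fail in rank four. Indeed, the Cayley plane and the flag manifold $F_4/\mathrm{Spin}(8)$ have positively curved metrics invariant under $T^4\subseteq F_4$, they have $b_4=0$, and their Euler characteristics are $3$ and $6$.

The motivation for \cite{AK2} was the generalization of Hopf's product conjecture to all products $N\times N$. Brendle and Hung \cite{BH} have recently announced a positively curved metric on $\s^2\times\s^2$. With symmetry of rank five, the generalized conjecture is true.

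\begin{maincor}\label{cor:Product}
If $N$ is closed and simply connected, then $N\times N$ has no metric of positive sectional curvature invariant under an effective $T^5$-action. More generally, let $M$ be as in Theorem \ref{thm:Model} with $\dim M$ divisible by four. If $M$ is a product of two manifolds of positive dimension, then $\chi(M)=2$.
\end{maincor}

We also lower the rank in Nienhaus's classification from six to five. The same two examples show that this is optimal.

\begin{maincor}\label{cor:Odd}
Let $M$ be as in Theorem \ref{thm:Model}. If the odd Betti numbers of $M$ vanish, then $M$ has the rational cohomology ring of $\bar M$.
\end{maincor}

We remark that the homeomorphism and diffeomorphism results in \cite[Corollary D]{AK2} are deduced from $\chi(M)=2$ alone, so they too hold in rank five.

\smallskip

The logarithm in \cite{AK2} comes from the search for an involution whose fixed-point set connects two given fixed points. We connect fixed points in a different way. For a torus action on $M$, let $M_k$ be the union of the orbits of dimension at most $k$.

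\begin{main}\label{thm:Skeleton}
If a torus acts isometrically on a closed, connected, positively curved Riemannian manifold $M$, then the pair $(M,M_k)$ is $(k-1)$-connected for all $k\geq1$. In particular, $M_2$ is connected.
\end{main}

For $k=1$, this says that there is an orbit of dimension at most one, as shown by Berger \cite{Berger} and Sugahara \cite{Sugahara}. The standard action of $T^{k+1}$ on $\s^{2k+1}$ shows that the bound is sharp for every $k$. The proof develops Berger's idea of minimizing the length of a Killing field, and the gain in index from orbit directions is reminiscent of Wilking's connectedness lemma \cite{Wilking}.

Two more steps lead to Theorem \ref{thm:Model}. Section \ref{sec:Three} excludes the additional cohomology type of \cite{NW} for subgroups of codimension two in $T^5$. This is the only use of \cite{NW}, and it is not needed if $\dim T\geq6$. Section \ref{sec:Model} recovers a linear action from the graph formed by the fixed points. Such graphs were analyzed in \cite{HsiangSu,GW,KWW1,Nienhaus} for manifolds without odd rational cohomology, and the use of real projective combinatorics for this purpose is due to Nienhaus. Since we allow odd cohomology, we give complete arguments.

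We do not determine the cohomology ring of $M$. Whether the hypothesis on odd Betti numbers can be removed from Corollary \ref{cor:Odd} remains open.

\bigskip\section{Preliminaries}\label{sec:Prelim}\bigskip

Cohomology has rational coefficients. Except in Section \ref{sec:Skeleton}, $M^{2n}$ and $T$ are as in Theorem \ref{thm:Model}, and $d=\dim T\geq5$.

Set $\Gamma=\Hom(T,\s^1)$ and $\GQ=\Gamma\otimes\Q$, so that $R=H^*(BT)$ is the symmetric algebra of $\GQ$. Lines and planes are linear subspaces of $\GQ$, and $\alpha_L$ denotes a nonzero vector in the line $L$. For a subgroup $\Lambda\subseteq\Gamma$, let $M^\Lambda$ be the fixed-point set of the common kernel of $\Lambda$, and let $M^\Lambda_x$ be its component at $x$. For a subspace $P\subseteq\GQ$, we write $P$ in place of $P\cap\Gamma$. Its common kernel is a subtorus $T_P$. At a fixed point $x$, let $W_x$ be the multiset of the $n$ weights, taken up to sign and including zeros. The weights span $\GQ$, and $\dim M^\Lambda_x=2|W_x\cap\Lambda|$.

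We use the following results.
\begin{itemize}
\item Each component $N$ of $M^\Lambda$ is totally geodesic, even-dimensional, and orientable \cite[Section 1]{KWW1}. It is therefore simply connected, and it contains a fixed point of $T$ \cite{Berger}. Moreover, $\chi(N)=\chi(N^T)$.
\item Let $N_1$ and $N_2$ be closed, totally geodesic submanifolds of a closed, positively curved $m$-manifold, with codimensions $k_1\geq k_2$. The inclusion of $N_i$ is $(m-2k_i+1)$-connected \cite{Wilking}. If $k_1+k_2\leq m$, then $N_1$ and $N_2$ intersect \cite{Frankel}, and $N_1\cap N_2\to N_1$ is $(m-k_1-k_2)$-connected \cite{Wilking}.
\item (Localization \cite{Hsiang,AB}) Let $N$ be a closed $T$-manifold and $f\in R$ an irreducible polynomial. After localizing at the prime ideal $(f)$, the ring $H_T^*(N)$ restricts isomorphically to $H^*_T(N^{T_L})$ if $f=\alpha_L$, and to $H_T^*(N^T)$ if $f$ is not linear. If $N$ is oriented, then $\int_Nh=\sum_F\int_Fh/e(\nu_F)$, where $F$ runs over the components of $N^T$ and $e(\nu_F)$ is the equivariant Euler class of the normal bundle.
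\item (Sylvester--Gallai \cite{BM}) If finitely many lines in a rational vector space span a subspace of dimension at least three, then some plane contains exactly two of them.
\end{itemize}

Call a manifold \emph{standard} if it has the cohomology ring of a point, an even-dimensional sphere, or a complex or quaternionic projective space. If $N$ is standard and not a point, let $2s(N)$ be the degree of the generator. Then $\dim N=2s(N)(\chi(N)-1)$, and $s(N)\leq2$ if $\chi(N)\geq3$. The $R$-algebra $H_T^*(N)$ is generated by any lift of the generator.

\begin{theorem}[{\cite[Theorem A]{Nienhaus}, \cite[Theorem B]{NW}}]\label{thm:Known}
Let $F$ be a fixed-point component of an effective, isometric $T^r$-action on a closed, orientable, positively curved manifold of even dimension. If $r\geq4$, then $F$ is standard. If $r=3$, then $F$ is standard or has the cohomology ring of $\s^2\times\HP^k$ for some $k\geq1$.
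\end{theorem}

The case $r>4$ follows from the case $r=4$ by passing to a generic subtorus. As in \cite{KWW1}, the result extends to disconnected groups.

\begin{lemma}\label{lem:Disconnected}
If $\Lambda$ has rank at most $d-4$, then every component of $M^\Lambda$ is standard.
\end{lemma}

\begin{proof}
Let $x$ be a fixed point, and let $P$ be the span of $\Lambda$. Choose weights at $x$ that form a basis of $\GQ/P$, and let $\Lambda'$ be the group that they generate together with $\Lambda$. Then $T_P$ acts with finite kernel on $M'=M^{\Lambda'}_x$. Since $\Lambda'\cap P=\Lambda$, the manifold $M^\Lambda_x$ is a fixed-point component of this action. Now apply Theorem \ref{thm:Known}.
\end{proof}

In particular, every component $F$ of $M^T$ is standard. We place $\chi(F)$ formal \emph{vertices} at a point of each $F$, and we write $V$ for the set of all vertices. A component $N$ of $M^\Lambda$ then contains $\chi(N)$ vertices. If the components of $M^\Lambda$ are standard and $x\neq y$ are vertices, set
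\[
s_{xy}(\Lambda)=\begin{cases}s(N)&\text{if $x$ and $y$ lie in the same component $N$ of $M^\Lambda$,}\\0&\text{otherwise.}\end{cases}
\]
For now, this is defined when $\Lambda$ has rank at most one.

Let $h(x)\in R$ be the restriction of an equivariant class $h$ to $x$. Define a surjective $R$-linear map $\partial_{xy}:H_T^*(M^T)\to R$ as follows. If $x$ and $y$ lie in different components of $M^T$, then $\partial_{xy}h=h(x)-h(y)$. If both lie in $F$, then $\partial_{xy}h$ is the coefficient in $h|_F\in R\otimes H^*(F)$ of a fixed generator of $H^*(F)$. In both cases,
\[\partial_{xy}(hh')=h(x)\,\partial_{xy}h'+h'(y)\,\partial_{xy}h.\]
The next lemma is a form of the splitting principle of Chang--Skjelbred and Hsiang \cite{CS,Hsiang}.

\begin{lemma}\label{lem:Split}
Let $x\neq y$ be vertices in a component $N$ of $M^\Lambda$. Then $\partial_{xy}H_T^*(N)$ is a nonzero ideal of $R$, and the greatest common divisor of its elements is
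\[\pi_{xy}(\Lambda)=\prod_L\alpha_L^{\,s_{xy}(\Lambda\cap L)-s_{xy}(0)},\]
where $L$ runs over all lines. If $N$ is standard and $v$ lifts a generator of $H^*(N)$, then $\partial_{xy}v$ is a nonzero rational multiple of $\pi_{xy}(\Lambda)$.
\end{lemma}

\begin{proof}
By localization, the ideal is nonzero, and the greatest common divisor has only linear factors. By the product rule, the ideal is generated by $\partial_{xy}v$ if $N$ is standard. It remains to find the exponent of $\alpha_L$, and for this we may replace $N$ by $N^{T_L}$. If $x$ and $y$ lie in different components of $N^{T_L}$, the ideal becomes $R$. Otherwise they lie in a standard component $N'$ of $M^{\Lambda\cap L}$. Choose a generator $v'$ of $H_T^*(N')$ that is pulled back from $H^*_{T/T_L}(N')$. Then $\partial_{xy}v'$ is a nonzero multiple of a power of $\alpha_L$, and the exponent is $s(N')-s_{xy}(0)$ for degree reasons.
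\end{proof}

Comparing degrees, and restricting generators to submanifolds, we obtain
\begin{gather}
s_{xy}(\Lambda)-s_{xy}(0)=\sum_L\bigl(s_{xy}(\Lambda\cap L)-s_{xy}(0)\bigr),\label{eqn:Add}\\
s_{xy}(\Lambda')\leq s_{xy}(\Lambda)\quad\text{for }\Lambda'\subseteq\Lambda,\label{eqn:Mono}
\end{gather}
whenever these numbers are defined.

\bigskip\section{Proof of Theorem E}\label{sec:Skeleton}\bigskip

The sets $M_k$ are subcomplexes of a triangulation of $M$ compatible with the orbit types. The main step concerns the top stratum.

\begin{lemma}\label{lem:Top}
Let a torus of dimension $d\geq2$ act isometrically and with finite kernel on a closed, connected, positively curved manifold $M$. Then $(M,M_{d-1})$ is $(d-2)$-connected.
\end{lemma}

\begin{proof}
Identify the Lie algebra $\mathfrak t$ with a space of commuting Killing fields. Choose a linear form $\xi$ on $\mathfrak t$ that does not vanish on any of the finitely many nonzero isotropy algebras, set $\mathfrak k=\ker\xi$, and define
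\[\rho(p)=\min\left\{\tfrac12|X(p)|^2~:~X\in\mathfrak t,\ \xi(X)=1\right\}.\]
The zero set of $\rho$ is $M_{d-1}$. Away from this set, the minimizer is unique and smooth in $p$, so $\rho$ is smooth there. Since $\rho$ is nonnegative and upper semicontinuous, it is continuous on $M$.

We claim that every critical point $p\notin M_{d-1}$ has index at least $d-1$. Let $X$ be the minimizer at $p$. The $(d-1)$-dimensional space $\mathfrak k(p)$ is perpendicular to $X(p)$. Since $\frac12|X|^2\geq\rho$ with equality at $p$, the point $p$ is critical for $|X|^2$, and so $\nabla_XX=0$ at $p$. The skew-symmetric map $\nabla X$ therefore preserves $X(p)^\perp$, and
\[U=\{w\in X(p)^\perp~:~\nabla_wX\in\mathfrak k(p)\}\]
has dimension at least $d-1$.

Given $0\neq w\in U$, choose $Y\in\mathfrak k$ with $Y(p)=-\nabla_wX$. Let $c$ be the geodesic with $c'(0)=w$, and set $J(t)=(X+tY)(c(t))$. Then $\rho(c(t))\leq\frac12|J(t)|^2$ with equality at $t=0$. Killing fields are Jacobi fields along $c$, so
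\[J'(0)=0\qquad\text{and}\qquad J''(0)=-R(X,w)w+2\nabla_wY.\]
Because $X$ and $Y$ are commuting Killing fields, we have at $p$
\[\langle\nabla_wY,X\rangle=-\langle\nabla_XY,w\rangle=-\langle\nabla_YX,w\rangle=\langle\nabla_wX,Y\rangle=-|Y|^2.\]
It follows that
\[\Hess\rho\,(w,w)\leq-\langle R(X,w)w,X\rangle-2|Y(p)|^2<0,\]
which proves the claim.

In particular, the minimum of $\rho$ is zero, so $M_{d-1}$ is nonempty. Choose a neighborhood that strongly deformation retracts onto $M_{d-1}$, and a regular value $\ep>0$ such that $\{\rho\leq\ep\}$ lies in this neighborhood. A $C^2$-small perturbation with compact support in $\{\rho>\ep\}$ turns $\rho$ into a Morse function on $\{\rho\geq\ep\}$ with all indices at least $d-1$. Hence a map $(D^j,\s^{j-1})\to(M,M_{d-1})$ with $j\leq d-2$ can be deformed, relative to the boundary, first into $\{\rho\leq\ep\}$ and then into $M_{d-1}$.
\end{proof}

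\begin{proof}[Proof of Theorem \ref{thm:Skeleton}]
For $j\geq k$, the set $M_{j+1}$ is obtained from $M_j$ by adding the finitely many fixed-point components $N$ of subtori of codimension $j+1$ whose principal orbits have dimension $j+1$. Each $N$ is totally geodesic, and two of them meet only inside $M_j$. By Lemma \ref{lem:Top}, each pair $(N,N\cap M_j)$ is $(j-1)$-connected. Hence so is $(M_{j+1},M_j)$, and the theorem follows.
\end{proof}

\bigskip\section{Subgroups of codimension two}\label{sec:Three}\bigskip

In this section, we prove the following.

\begin{proposition}\label{pro:Standard}
If $\Lambda$ has rank at most two, then every component of $M^\Lambda$ is standard.
\end{proposition}

By Lemma \ref{lem:Disconnected}, we may assume that $d=5$ and that the weights of the component $M^\Lambda_x$ in question span a plane $P$. Then $T$ acts with finite kernel on the manifold $M'$ in the proof of that lemma. Replacing $M$ by $M'$, we see that it suffices to consider components of $M^P$ for planes $P$. Call such a component \emph{exceptional} if it is not standard. By Theorem \ref{thm:Known}, it then has the cohomology of $\s^2\times\HP^k$ with $k\geq1$.

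Let $N\subseteq M^P$ be exceptional. Lift generators of $H^2(N)$ and $H^4(N)$ to classes $\omega$ and $\eta$ in $H_T^*(N)$ that are pulled back from $H^*_{T/T_P}(N)$. The square of $\omega$ vanishes in $H^4(N)$. After completing the square and evaluating at a fixed point, we may therefore assume that $\omega^2=w^2$ for some $w\in P$. This determines $\omega$ up to scale. We call $\Q w$ the \emph{axis} of $N$.

\begin{lemma}\label{lem:Exceptional}
In this situation, $w\neq0$, and the following hold:
\begin{enumerate}
\item The components of $N^{\Q w}$ are two-spheres. Each contains exactly two fixed points, and $\omega$ takes the values $w$ and $-w$ at these. In particular, the fixed points in $N$ are isolated.
\item If $x,y\in N^T$ and $s_{xy}(L)>0$ for a line $L\subseteq P$, then $\omega(x)\neq\omega(y)$ if and only if $L$ is the axis.
\item If $x\neq y$ and $\omega(x)=\omega(y)$, then $\pi_{xy}(P)$ is a product of two elements of $P\setminus\Q w$, and $\eta(x)-\eta(y)$ is a nonzero rational multiple of it.
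\end{enumerate}
\end{lemma}

\begin{proof}
Let $K$ be a subtorus of codimension at most one on whose Lie algebra $w$ vanishes. Then $H_K^*(N)$ is a free module over $H^*(BK)[\omega]/(\omega^2)$. After passing to the fraction field of $H^*(BK)$, the cohomology of each component $Z$ of $N^K$ is a direct summand of it. Hence $\omega$ restricts to a nonzero class in $H^2(Z)$ with square zero. Since $Z$ is standard, it is a two-sphere.

If $w=0$, this applies to $T$ and to every $T_L$. Then $N$ has no nonzero weights at a fixed point and $\dim N=2$, which is false. So $w\neq0$. If $T$ fixed a component $Z$ of $N^{\Q w}$, then $\omega|_Z=\pm w+g$ with $0\neq g\in H^2(Z)$, which contradicts $\omega^2=w^2$. Thus $Z$ has two fixed points, and the generator $\omega$ separates them. This proves (a). Part (b) follows, since $\alpha_L$ divides $\omega(x)-\omega(y)\in\{0,\pm2w\}$. In (c), the ideal $\partial_{xy}H_T^*(N)$ is generated by $\eta(x)-\eta(y)$, so Lemma \ref{lem:Split} and (b) give the claim.
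\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:Standard}]
Suppose that $N\subseteq M^P$ is exceptional. Let $x\neq y$ be fixed points in $N$ with $\omega(x)=\omega(y)$, and let $a\subseteq P$ be a line with $s_{xy}(a)>0$. Such data exist by Lemma \ref{lem:Exceptional}, since $\chi(N)\geq4$. We show that $s_{xy}(a)=1$ for all such data $(N,x,y,a)$. We then produce such data with $s_{xy}(a)=2$.

Apply the Sylvester--Gallai theorem to the images of the weights at $x$ in $\GQ/P$. We obtain distinct three-dimensional subspaces $Q_1,Q_2\supseteq P$, each containing a weight outside $P$, such that all weights at $x$ in $Q=Q_1+Q_2$ lie in $Q_1\cup Q_2$. Set $N_i=M_x^{Q_i}$, labeled so that $\dim N_1\leq\dim N_2$. These submanifolds of $M^Q_x$ meet transversely at $x$. By Wilking's lemma, $N_1\cap N_2=N$, and $N\to N_1$ is $(\dim N)$-connected. Since $\dim N\geq6$, the classes $\omega$ and $\eta$ extend uniquely to $N_1$, we have $\omega^2=w^2$ on $N_1$, and
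\begin{equation}\label{eqn:Four}
H_T^4(N_1)=H^4(BT)\oplus H^2(BT)\,\omega\oplus\Q\eta.
\end{equation}

\emph{Step 1.} Let $p\in N^T$, and let $L\subseteq Q_1$ be a line other than $\Q w$ with $s_{pq}(L)>0$ for some $q$. Set $P'=L+\Q w$. The manifold $M_p^{P'}\subseteq N_1$ has dimension greater than two. By Lemma \ref{lem:Exceptional}(a), $\omega$ restricts to a nonzero class in its second cohomology, and this class has square zero. Hence $M_p^{P'}$ is exceptional with axis $\Q w$. Consequently $\omega(p)=\omega(q)$, and $\eta(p)-\eta(q)$ is a rational multiple of $\pi_{pq}(P')$. Modulo $w$, the polynomial $\pi_{pq}(P')$ is a nonzero multiple of $\alpha_L^2$.

\emph{Step 2.} Let $b\subseteq Q_1$ be any line not in $P$ that contains a weight at $x$, and let $z\neq x$ be a fixed point in $M_x^b$. Then $\omega(z)=\omega(x)$, and $\alpha_b$ divides $\eta(x)-\eta(z)$. So $z\notin N$ by Lemma \ref{lem:Exceptional}(c).

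We claim that $\eta(z)\neq\eta(x)$. The argument is taken from Nienhaus and Wulle \cite{NW}. Let $\nu$ be the normal bundle of $N_1$ in $M^Q_x$. If $\eta(z)=\eta(x)$, then by \eqref{eqn:Four} its equivariant first Pontryagin class has the same value at $x$ and $z$. This value is the sum of the squares of the weights of $\nu$. At $x$ these weights lie in $Q_2$, so the same is true at $z$. Thus
\[\dim M_z^{Q_2}\geq\dim M_x^Q-\dim N_1\geq\dim M_x^Q-\dim N_2.\]
By Frankel's theorem, $M_z^{Q_2}=N_2$. Hence $z\in N_1\cap N_2=N$, a contradiction.

\emph{Step 3.} No line $L\subseteq a+b$ has $s_{yz}(L)>0$. Indeed, $w\notin a+b$, so Step 1 would show that $\eta(y)-\eta(z)$ is a multiple of $\alpha_L^2$ modulo $w$. But $\eta(x)-\eta(y)$ and $\eta(x)-\eta(z)$ are nonzero multiples of $\alpha_a^2$ and $\alpha_b^2$ modulo $w$, so their difference has rank two.

The component $N''=M_x^{a+b}$ contains $x$, $y$, and $z$. By \eqref{eqn:Add}, it is not standard. Let $\omega''$ be its class of degree two. Lemma \ref{lem:Exceptional} shows that $\omega''(y)\neq\omega''(z)$, and hence that the axis of $N''$ is $a$ or $b$.

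\emph{Step 4.} Suppose that the axis is $b$, so that $\omega''(y)=\omega''(x)$. If a third line $b'\subseteq a+b$ contained a weight at $x$, then a fixed point $z'\neq x$ in $M_x^{b'}$ would have $\omega''(z')=\omega''(x)=\omega''(y)$. This contradicts Step 3 for $b'$ and $z'$. Therefore $M_x^a$ has codimension two in $N''$, and its inclusion is $3$-connected. However, $\omega''$ takes the same value at all fixed points of the standard manifold $M_x^a$, so it vanishes in $H^2(M_x^a)$. This is a contradiction.

Thus the axis of $N''$ is $a$. So $M_x^a$ is a two-sphere, and $s_{xy}(a)=1$, as claimed. Moreover, $\omega''(x)=\omega''(z)$. Hence $\eta(x)-\eta(z)$ is a nonzero multiple of both $\pi_{xz}(a+b)$ and $\pi_{xz}(b+\Q w)$. These two planes meet in $b$, so $s_{xz}(b)=2$. The data $(N'',x,z,b)$ contradict what we have just shown.
\end{proof}

\bigskip\section{The linear model}\label{sec:Model}\bigskip

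The numbers $s_{xy}(\Lambda)$ are now defined for all $\Lambda$ of rank at most two, and we only evaluate them on such groups. The definition gives
\begin{equation}\label{eqn:Count}
|W_x\cap\Lambda|=\sum_{y\neq x}s_{xy}(\Lambda),
\end{equation}
as well as the following \emph{triangle rule}: If two of $s_{xy}(\Lambda)$, $s_{yz}(\Lambda)$, and $s_{xz}(\Lambda)$ are positive, then all three are equal and at most two.

We call a pair of distinct vertices an \emph{edge}. We say that the edge $xy$ \emph{has weights} $\alpha_1,\ldots,\alpha_s\in\Gamma$ if $s_{xy}(\Lambda)=|\{i:\alpha_i\in\Lambda\}|$ for all $\Lambda$.

\begin{proposition}\label{pro:Model}
Either $\chi(M)=2$, or $\chi(M)\geq3$ and there exist $s\in\{1,2\}$ and vectors $\theta_x\in\GQ$ for $x\in V$ with the following property. Each edge $xy$ has the weight $\theta_x-\theta_y$ if $s=1$, and the two weights $\theta_x\pm\theta_y$ if $s=2$.
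\end{proposition}

Let $E_{xy}$ be the multiset that contains the zero subspace $s_{xy}(0)$ times and each line $L$ exactly $s_{xy}(L)-s_{xy}(0)$ times. Let $S_{xy}$ be its span. By \eqref{eqn:Add} and \eqref{eqn:Mono}, $s_{xy}(P)$ counts the members of $E_{xy}$ contained in $P$, and
\begin{equation}\label{eqn:Span}
s_{xy}(\Lambda)=s_{xy}(\Lambda\cap S_{xy}).
\end{equation}
By \eqref{eqn:Count}, we have $\sum_y|E_{xy}|=n$ and $\sum_yS_{xy}=\GQ$ for each $x$. In particular, $\chi(M)\geq2$. Theorem \ref{thm:Skeleton} enters through the next lemma.

\begin{lemma}\label{lem:Complete}
For a subgroup $\Lambda$ of any rank, two vertices lie in the same component of $M^\Lambda$ if and only if they are joined by a chain of edges $xy$, each of which has $s_{xy}(\Lambda')>0$ for some $\Lambda'\subseteq\Lambda$. Moreover, every $E_{xy}$ is nonempty.
\end{lemma}

\begin{proof}
Let $N$ be a component of $M^\Lambda$. By Theorem \ref{thm:Skeleton}, its orbits of dimension at most two form a connected set. This set is a finite union of components of sets $M^{\Lambda\cap P}$ with $P$ a plane. If two such components meet, they share a fixed point by Berger's theorem. This proves the first claim. Taking $\Lambda=\Gamma$, we see that any two vertices are joined by a chain of edges with $E_{xy}\neq\emptyset$. Finally, if $a\in E_{xy}$ and $b\in E_{yz}$, then $s_{xz}(a+b)>0$, so $E_{xz}\neq\emptyset$.
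\end{proof}

Assume for the rest of this section that $\chi(M)\geq3$. For a triangle of distinct vertices $xyz$, write $A=E_{xy}$, $B=E_{yz}$, and $C=E_{xz}$. Let $S_A$, $S_B$, and $S_C$ be their spans, and let $S$ be the sum of the three. If $b\in B$, then $s_{xy}(P)=s_{xz}(P)$ for all $P\supseteq b$. In other words, $A$ and $C$ have the same image modulo $b$, with multiplicities. It follows that all $E_{xy}$ have the same size $s$, and that
\begin{equation}\label{eqn:Hyper}
S=S_A+e\quad\text{for every }e\in B\cup C.
\end{equation}
The same holds after permuting $A$, $B$, and $C$.

\begin{lemma}\label{lem:Rank}
Every edge satisfies $\dim S_{xy}\leq4$.
\end{lemma}

\begin{proof}
We first show that $A=B=C$, and that this multiset consists of lines, in any triangle with $\dim S\geq5$.

Suppose that $0\in A$. Then $B=C$, and $B$ spans $S$. No plane contains three members of $B$, so $0\notin B$. Fix $b_0\in B$, and apply the Sylvester--Gallai theorem to the common image of $A$ and $B$ in $S/b_0$. We obtain $b_1,b_2\in B$ such that the plane $P=b_1+b_2$ contains no other line of $A\cup B$. By the triangle rule, $s_{xy}(P)=2$ and $s_{xy}(b_i)=1$. The latter means that $A$ contains zero once and contains neither $b_i$. So $s_{xy}(P)=1$, a contradiction.

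By symmetry, all members of $A$, $B$, and $C$ are lines. A line in two of these multisets lies in all three with the same multiplicity. Removing the common lines leaves disjoint multisets $A'$, $B'$, and $C'$ of equal size. Suppose that they are nonempty. A plane that contains members of two of $A$, $B$, and $C$ contains equally many members of $A'$, $B'$, and $C'$. In particular, if $L$ is a common line and $a\in A'$, then $L+a$ contains some $b\in B'$, and so $L\subseteq a+b$. Hence $A'\cup B'\cup C'$ spans $S$.

We now use the argument of Edelstein and Kelly \cite{EK}. Let $P_0$ be a plane containing members of all of $A'$, $B'$, and $C'$. These three sets have the same nonzero images in $S/P_0$. By the Sylvester--Gallai theorem, some plane in $S/P_0$ contains exactly two of the images. Lift one to $a\in A'$ and the other to $b\in B'$. The plane $a+b$ contains a member of $C'$, whose image is a third line. This contradiction shows that $A=B=C$.

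Now suppose that some $S_{xy}$ has dimension at least five. By the above, all edges have the same multiset $E$, and all fixed points are isolated. Choose distinct lines $a,b\in E$. By the triangle rule, each has multiplicity one, and $a+b$ contains no other member of $E$. Each of $M^a$ and $M^b$ has a single component, $N_a$ and $N_b$ respectively. The weights of $N_a$ at a fixed point are the normal weights of $N_b$ in $M^{a+b}$. The normal representation of $T_b$ is constant along $N_b$, so the weights of $N_a$ are the same at all fixed points, up to sign.

A generator $v\in H_T^2(N_a)$ can be chosen with values $t_x\alpha_a$, where the $t_x$ are distinct rational numbers. Let $t_x<t_y$ be the two smallest. The class $\prod_{z\neq x,y}(v-t_z\alpha_a)$ has degree less than $\dim N_a$, so its integral vanishes. The localization formula gives $\prod_z(t_z-t_x)=\prod_z(t_z-t_y)$, where $z\neq x,y$. This is impossible.
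\end{proof}

Let $r=\max\dim S_{xy}$, so that $1\leq r<d$. Call an edge \emph{full} if $\dim S_{xy}=r$, and a triangle \emph{nondegenerate} if $\dim S>r$. By \eqref{eqn:Hyper}, all edges of a nondegenerate triangle are full, and each of $S_A$, $S_B$, and $S_C$ is a hyperplane in $S$ that contains no member of the other two multisets. If $xy$ is full and $S_{xz}\not\subseteq S_{xy}$, then $xyz$ is nondegenerate. So every full edge lies in a nondegenerate triangle.

\begin{lemma}\label{lem:Triangle}
We have $r=s\leq2$. If $s=1$, the edges of a nondegenerate triangle have weights $\alpha$, $\beta$, and $\gamma$ with $\alpha+\beta+\gamma=0$. If $s=2$, they have weights $\theta_x\pm\theta_y$, $\theta_y\pm\theta_z$, and $\theta_x\pm\theta_z$ for some linearly independent $\theta_x$, $\theta_y$, and $\theta_z$.
\end{lemma}

\begin{proof}
Let $a\in A$ and $b\in B$. The plane $P=a+b$ meets $S_A$, $S_B$, and $S_C$ in three distinct lines $a$, $b$, and $c$, which have the same multiplicity $\mu\in\{1,2\}$ in $A$, $B$, and $C$. Choose nonzero vectors $\alpha\in a$, $\beta\in b$, and $\gamma\in c$ with sum zero. For a generator $v$ of $H_T^*(M_x^P)$, the differences $v(x)-v(y)$, $v(y)-v(z)$, and $v(z)-v(x)$ are nonzero multiples of $\alpha^\mu$, $\beta^\mu$, and $\gamma^\mu$. The three squares are linearly independent, so $\mu=1$.

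Let $D_a$ be the set of rational $k>0$ with $k\alpha\in\Gamma$ and $s_{xy}(\Z k\alpha)>0$, and define $D_b$ and $D_c$ similarly. These sets are nonempty, and they are finite by \eqref{eqn:Count}. For $k\in D_a$ and $l\in D_b$, the group $\Z k\alpha+\Z l\beta$ meets $c$ in $\Z\lcm(k,l)\gamma$, where $\lcm(k,l)$ is the positive generator of $\Z k\cap\Z l$. The triangle rule and \eqref{eqn:Span} give $\lcm(k,l)\in D_c$. By symmetry, the largest element of $D_a\cup D_b\cup D_c$ lies in all three sets and is an integer multiple of every element. Rescale $\alpha$, $\beta$, and $\gamma$ so that it equals one. For $\Lambda\subseteq a$, the number $s_{xy}(\Lambda)$ is then one if $\alpha\in\Lambda$ and zero otherwise. This characterizes $\pm\alpha$ independently of $b$.

By \eqref{eqn:Add}, the three edges therefore have sets of weights $\hat A$, $\hat B$, and $\hat C$, each of size $s$. For all $\alpha\in\hat A$ and $\beta\in\hat B$, one of $\alpha\pm\beta$ lies in $\hat C$ up to sign. Let $f$ and $g$ be linear forms on $S$ with kernels $S_C$ and $S_A$. Then $|f|$ is a nonzero constant on $\hat A\cup\hat B$. Choose the signs of the weights so that $f$ is constant on $\hat A\cup\hat B$ and $g$ is positive on $\hat C$. For fixed $\beta$, the $s$ vectors $\alpha-\beta$ lie in $\hat C$ up to sign, and $g$ has the same value on all of them. So they form the set $\hat C$ or the set $-\hat C$. Summing, we find
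\[\sum_{\alpha\in\hat A}\alpha-s\beta=\pm\sum_{\gamma\in\hat C}\gamma.\]
Thus there are at most two vectors $\beta$, and $r=s\leq2$. If $\hat A=\{\alpha,\alpha'\}$ and $\hat B=\{\beta,\beta'\}$, then both signs occur, so $\alpha+\alpha'=\beta+\beta'$. In this case, set $\theta_y=\frac12(\alpha+\alpha')$, $\theta_x=\alpha-\theta_y$, and $\theta_z=\beta-\theta_y$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:Model}]
Once vectors $\theta_x$ have been chosen, call an edge \emph{good} if it has the weights stated in the proposition. We use the following observation.

\smallskip\noindent$(*)$ If a line $L$ contains $S_{xy}$, $\theta_x$, and $\theta_y$ but not $\theta_z$, and if $xz$ and $yz$ are good, then $xy$ is good.\smallskip

To see this, it suffices by \eqref{eqn:Span} to consider $\Lambda\subseteq L$. Set $\Lambda'=\Lambda+\Z(\theta_x-\theta_z)$. Then $\Lambda'\cap L=\Lambda$, so $s_{xy}(\Lambda)=s_{xy}(\Lambda')=s_{zy}(\Lambda')$. Moreover, for $\ep=\pm1$, we have $\theta_z-\ep\theta_y\in\Lambda'$ if and only if $\theta_x-\ep\theta_y\in\Lambda$.

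\emph{Suppose that $s=1$.} Fix a vertex $o$, set $\theta_o=0$, and let $\theta_x$ be the weight of $ox$, with a sign to be chosen. These vectors span $\GQ$. If $\theta_x$ and $\theta_y$ are independent, then $xy$ has weight $\theta_x-\ep_{xy}\theta_y$ for some sign $\ep_{xy}$. If $\theta_x$, $\theta_y$, and $\theta_z$ are independent, then $\ep_{xy}\ep_{yz}\ep_{xz}=1$, because the weights of a triangle span at most a plane.

For any four vertices, some $\theta_z$ lies outside the span of their vectors. Coning off with $z$ shows that the product of the signs around a closed path of length at most four is one. It also shortens any longer closed path without changing the product. So all such products are one, and we can choose the signs of the $\theta_x$ so that every $\ep_{xy}=1$. An edge $xz$ with $\theta_x=0$ is good, since $x$ then lies in the same component of $M^T$ as $o$. If $\theta_x$ and $\theta_y$ lie in a line $L$, then $S_{xy}\subseteq L$ by \eqref{eqn:Hyper}, and $(*)$ applies.

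\emph{Suppose that $s=2$.} Let $V^*$ be the set of endpoints of full edges, and let $x\in V^*$. The planes $S_{xy}$ of the full edges at $x$ span $\GQ$. Any two distinct ones belong to a nondegenerate triangle, so they meet in a line. As $d>3$, they all contain a common line $L_x$. In each nondegenerate triangle at $x$, the vector $\theta_x$ of Lemma \ref{lem:Triangle} spans $L_x$. If $xy$ has weights $\alpha$ and $\alpha'$, then $\theta_x$ is, up to sign, the one of $\frac12(\alpha\pm\alpha')$ that lies in $L_x$. So $\pm\theta_x$ is the same for two such triangles with a common edge at $x$, and hence for all of them. This defines $\theta_x$ for $x\in V^*$, and all full edges are good. Set $\theta_y=0$ for $y\notin V^*$.

Let $xy$ be an edge that is not full. If $x\in V^*$, then $S_{xy}$ lies in the plane of every full edge at $x$, so $S_{xy}\subseteq L_x$. There are three cases.

If $x,y\in V^*$, choose a full edge $xz$ with $\theta_z\notin L_x+L_y$. Since $\theta_z\in S_{xy}+S_{yz}$, the edge $yz$ is full. Then $L_y\subseteq S_{xy}+S_{xz}=L_x+L_z$, which forces $L_y=L_x$. Now $(*)$ applies.

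If $x\in V^*$ and $y\notin V^*$, choose a full edge $xz$. Let $k>0$ be any rational number with $k\theta_x\in\Gamma$ and $s_{xy}(\Z k\theta_x)>0$, and set $l=\lcm(k,1)$. The group $\Z k\theta_x+\Z(\theta_x-\theta_z)$ meets $L_z$ in $\Z l\theta_z$, so $s_{zy}(\Z l\theta_z)>0$. Exchanging $x$ and $z$ gives $s_{xy}(\Z l\theta_x)>0$. Hence $\Lambda=\Z l\theta_x+\Z l\theta_z$ has $s_{xz}(\Lambda)>0$, so it contains one of $\theta_x\pm\theta_z$. Thus $l=1$, which means that $\theta_x\in\Z k\theta_x$, and $s_{xy}(\Z\theta_x)=s_{xz}(\Lambda)=2$. So $xy$ has the weight $\theta_x$ twice, and it is good.

If $x,y\notin V^*$, then $S_{xy}\subseteq S_{xz}+S_{yz}\subseteq L_z$ for all $z\in V^*$. So $S_{xy}=0$, and $xy$ is good.
\end{proof}

\bigskip\section{Proof of Theorems A and B}\label{sec:Proof}\bigskip

Write $\chi=\chi(M)$. If $\chi=2$, let $\bar M$ be the unit sphere in $\R\oplus T_xM$ for a fixed point $x$. Otherwise, let $\bar M$ be $\CP^{\chi-1}$ or $\HP^{\chi-1}$ according to whether $s=1$ or $s=2$, with $T$ acting on the homogeneous coordinates through the $\theta_x$. This action is well defined because the weights of all edges lie in $\Gamma$. In each case, the vertices of $M$ and $\bar M$ correspond so that the functions $s_{xy}$ agree.

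These functions determine the components of $M^T$ and their cohomology rings. By \eqref{eqn:Count}, they determine the number of weights in each cyclic subgroup of $\Gamma$, and hence the isotropy representations. By Lemma \ref{lem:Complete}, they determine which vertices lie in the same component of $M^H$, and hence the dimensions and Euler characteristics of these components. This proves (b) and (c) of Theorem \ref{thm:Model}, as well as $\chi(M)=\chi(\bar M)$.

Let $\cA\subseteq H_T^*(M^T)$ be the ring of classes that extend to $M^L$ for every line $L$. It contains the image of $H_T^*(M)$. Define
\[I(h)=\sum_F\int_Fh/e(\nu_F),\]
where $F$ runs over the components of $M^T$. Then $I(\cA)\subseteq R$. Indeed, for each line $L$, we can rewrite $I(h)$ as $\sum_N\int_Nh/e(\nu_N)$, summed over the components $N$ of $M^L$, and this expression has no pole along $\alpha_L$.

\begin{lemma}\label{lem:Generator}
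Suppose that $\chi\geq3$. Then $\cA$ has an $R$-basis $1,u,\ldots,u^{\chi-1}$ with $\deg u=2s$, where $I(u^j)=0$ for $j<\chi-1$ and $\kappa=I(u^{\chi-1})$ is a nonzero rational number. The induced homomorphism
\[\phi:H_T^*(M)\longrightarrow\cA\otimes_R\Q=\Q[u]/(u^\chi)\]
maps the equivariant first Pontryagin class $p_1^T$ of $M$ to a nonzero multiple of $u^{2/s}$.
\end{lemma}

\begin{proof}
The value of $p_1^T$ at $x$ is the sum of the squares of the weights, so
\begin{equation}\label{eqn:Pont}
p_1^T(x)=\begin{cases}\chi\,\theta_x^2-2\theta_x\sum_y\theta_y+\sum_y\theta_y^2&\text{if }s=1,\\[2pt](2\chi-4)\,\theta_x^2+2\sum_y\theta_y^2&\text{if }s=2.\end{cases}
\end{equation}
We first find $u\in\cA$ of degree $2s$ with $u(x)=\theta_x^s$. If $s=2$, take $u=(p_1^T-2\sum_y\theta_y^2)/(2\chi-4)$.

If $s=1$, let $N$ be a component of $M^P$, with $\dim P\leq2$, that contains more than one component of $M^T$. We claim that there is a unique $u_N\in H_T^2(N)$ with values $\theta_x$. Uniqueness holds since $H_T^2(N)=H^2(BT)\oplus\Q v$ for a generator $v$. For existence, enlarge $N$ so that its points $\theta_x$ span an affine plane. For $\theta_x\neq\theta_y$, we have $v(x)-v(y)=\lambda_{xy}(\theta_x-\theta_y)$ with $\lambda_{xy}\neq0$. These numbers agree on the three sides of every noncollinear triangle, so they are all equal. The claim follows. Any two lines lie in a plane, so the restriction of $u_N$ to a component of $M^T$ does not depend on $N$. This defines $u$. It lies in $\cA$, because every other component of a set $M^L$ is a component of $M^T$.

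Next, $\partial_{xy}u\neq0$ for all $x\neq y$. This is clear if $x$ and $y$ lie in different components of $M^T$. Otherwise, choose a vertex $z$ in another component and set $P=S_{xz}$. Then $s(M_x^P)=s$, and $u$ extends to a class on $M_x^P$ with $u(x)\neq u(z)$. This class is a generator, so Lemma \ref{lem:Split} applies.

It follows that $1,u,\ldots,u^{\chi-1}$ is a basis of $H_T^*(M^T)$ over the fraction field of $R$. The polynomial $I(u^j)$ has degree $s(j-\chi+1)$. So it vanishes for $j<\chi-1$, and $\kappa$ is rational. The pairing $I(hh')$ is nondegenerate, so $\kappa\neq0$. The matrix of the $I(u^{i+j})$ has determinant $\pm\kappa^\chi$, so it is invertible over $R$. Since $I(\cA)\subseteq R$, every element of $\cA$ has coefficients in $R$.

The last claim holds by definition if $s=2$. If $s=1$, then $p_1^T$ restricts to a polynomial in $u$ of degree at most two. There are at least three distinct vectors $\theta_x$, so its leading coefficient is $\chi$ by \eqref{eqn:Pont}.
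\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:Model}]
Choose a generic circle in $T$, and evaluate $R$ at a generator of its Lie algebra. The pairing $I(hh')$ becomes a nondegenerate symmetric form on $H^*(M^T;\R)$. Orient each $F$ so that the term of $e(\nu_F)$ in $H^0(F;\R)$ is positive. Scaling the other terms to zero deforms the form, through nondegenerate forms, to a sum of positive multiples of the Poincar\'e pairings of the $F$. Its signature is therefore $\sum_F\sigma(F)$, which equals $\sigma(M)$ (see \cite[p.~72]{HBJ}).

If $\chi=2$, the form has rank two and $I(1)=0$, so $\sigma(M)=0$. If $\chi\geq3$, its matrix in the basis $1,u,\ldots,u^{\chi-1}$ vanishes above the antidiagonal. So $\sigma(M)$ is zero for even $\chi$ and $\pm1$ for odd $\chi$. This proves (a).

For (d), suppose that $\chi\geq3$ and $p_1(M)=0$. Since $H^1(M)=0$, the Serre spectral sequence of the Borel fibration shows that $p_1^T\in H^2(BT)\cdot H_T^2(M)$. Then $\phi(p_1^T)=0$, which contradicts Lemma \ref{lem:Generator}.
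\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Euler}]
Since $b_4(M)=0$, Theorem \ref{thm:Model}(d) shows that $\bar M$ is a sphere. Everything except the claim about Pontryagin numbers now follows from Theorem \ref{thm:Model}, with $H$ the closure of the group generated by $g$.

Let $V=\{x,y\}$, and let $h\in H_T^*(M)$ have degree less than $2n$. Then $\partial_{xy}h$ has smaller degree than its divisor $\pi_{xy}(\Gamma)$, so it vanishes. Hence $h$ restricts on $M^T$ to an element of $R$. Since $I(1)=0$, every Pontryagin number involving more than one factor vanishes. The remaining one vanishes by Hirzebruch's signature theorem, because $\sigma(M)=0$.
\end{proof}

\bigskip\section{Proof of Corollaries C and D}\bigskip

\begin{proof}[Proof of Corollary \ref{cor:Product}]
Suppose that $M^{2n}=N_1\times N_2$ with $n$ even and $\chi(M)\geq3$. For $h\in H_T^{2n}(M)$, the integral of $h$ is $\kappa$ times the coefficient of $\phi(h)$. So $p_1(M)^{n/2}\neq0$ by Lemma \ref{lem:Generator}. Write $p_1(M)=q_1+q_2$ with $q_i\in H^4(N_i)$. It follows that $\dim N_i=4k_i$ for some $k_i\geq1$, and that $q_1^{k_1}q_2^{k_2}\neq0$.

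We claim that the $q_i$ lift to $H_T^4(M)$. As $H^1(M)=0$, the only obstruction is the differential $d_2$ of the Serre spectral sequence, whose components are derivations $\iota$ of $H^*(M)$ of degree $-1$. Write $\iota q_1=\zeta_1+\zeta_2$ with $\zeta_i\in H^3(N_i)$. Then
\[0=\iota\bigl(q_1^{k_1+1}\bigr)=(k_1+1)\,q_1^{k_1}\zeta_2,\]
so $\iota q_1\in H^3(N_1)$. Likewise $\iota q_2\in H^3(N_2)$. Since $p_1(M)$ lifts, $\iota q_1+\iota q_2=0$. So both terms vanish, and the claim holds.

The map $\phi$ sends the lifts to multiples of $u^{2/s}$. These are nonzero because $q_1^{k_1}q_2^{k_2}\neq0$. But then $q_1^{k_1+k_2}\neq0$, which is impossible. Hence $\chi(M)=2$.

Finally, if $M=N\times N$, then $\chi(N)^2=\chi(M)\geq2$. So $\dim N$ is even, and the above gives $\chi(N)^2=2$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Odd}]
If $\chi(M)=2$, then $M$ is a rational sphere. Otherwise, we use the lemma of Chang and Skjelbred \cite{CS}. Since the odd Betti numbers vanish, it states that $H_T^*(M)$ restricts isomorphically onto $\cA$. By Lemma \ref{lem:Generator},
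\[H^*(M)\cong\cA\otimes_R\Q\cong\Q[u]/(u^\chi)\cong H^*(\bar M).\]
Alternatively, one can combine Proposition \ref{pro:Standard} with \cite[Theorem C]{Nienhaus}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AK1} M.~Amann and L.~Kennard, \emph{Topological properties of positively curved manifolds with symmetry}, Geom. Funct. Anal. \textbf{24} (2014), 1377--1405.

\bibitem{AK2} M.~Amann and L.~Kennard, \emph{On a generalized conjecture of Hopf with symmetry}, Compos. Math. \textbf{153} (2017), 313--322; arXiv:1402.7255.

\bibitem{AB} M.~F. Atiyah and R.~Bott, \emph{The moment map and equivariant cohomology}, Topology \textbf{23} (1984), 1--28.

\bibitem{Berger} M.~Berger, \emph{Trois remarques sur les vari\'et\'es riemanniennes \`a courbure positive}, C. R. Acad. Sci. Paris \textbf{263} (1966), A76--A78.

\bibitem{BM} P.~Borwein and W.~O.~J. Moser, \emph{A survey of Sylvester's problem and its generalizations}, Aequationes Math. \textbf{40} (1990), 111--135.

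\bibitem{BH} S.~Brendle and P.-K. Hung, \emph{A metric on $S^2\times S^2$ with positive sectional curvature}, preprint, 2026.

\bibitem{CS} T.~Chang and T.~Skjelbred, \emph{The topological Schur lemma and related results}, Ann. of Math. \textbf{100} (1974), 307--321.

\bibitem{EK} M.~Edelstein and L.~M. Kelly, \emph{Bisecants of finite collections of sets in linear spaces}, Canad. J. Math. \textbf{18} (1966), 375--380.

\bibitem{Frankel} T.~Frankel, \emph{Manifolds with positive curvature}, Pacific J. Math. \textbf{11} (1961), 165--174.

\bibitem{GW} O.~Goertsches and M.~Wiemeler, \emph{Positively curved GKM-manifolds}, Int. Math. Res. Not. (2015), 12015--12041.

\bibitem{Grove} K.~Grove, \emph{Developments around positive sectional curvature}, Surv. Differ. Geom. \textbf{13} (2009), 117--133.

\bibitem{HBJ} F.~Hirzebruch, T.~Berger, and R.~Jung, \emph{Manifolds and modular forms}, Vieweg, 1992.

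\bibitem{Hsiang} W.-Y. Hsiang, \emph{Cohomology theory of topological transformation groups}, Springer, 1975.

\bibitem{HsiangSu} W.-Y. Hsiang and J.~C. Su, \emph{On the geometric weight system of topological actions on cohomology quaternionic projective spaces}, Invent. Math. \textbf{28} (1975), 107--127.

\bibitem{KWW1} L.~Kennard, M.~Wiemeler, and B.~Wilking, \emph{Splitting of torus representations and applications in the Grove symmetry program}, arXiv:2106.14723.

\bibitem{KWW2} L.~Kennard, M.~Wiemeler, and B.~Wilking, \emph{Positive curvature, torus symmetry, and matroids}, J. Eur. Math. Soc. (2025), DOI 10.4171/JEMS/1656.

\bibitem{Nienhaus} J.~Nienhaus, \emph{An improved four-periodicity theorem and a conjecture of Hopf with symmetry}, arXiv:2211.13151.

\bibitem{NW} J.~Nienhaus and D.~Wulle, \emph{The Hopf conjecture with $T^3$-symmetry}, arXiv:2610.22173.

\bibitem{Sugahara} K.~Sugahara, \emph{The isometry group and the diameter of a Riemannian manifold with positive curvature}, Math. Japon. \textbf{27} (1982), 631--634.

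\bibitem{Wallach} N.~R. Wallach, \emph{Compact homogeneous Riemannian manifolds with strictly positive curvature}, Ann. of Math. \textbf{96} (1972), 277--295.

\bibitem{Wilking} B.~Wilking, \emph{Torus actions on manifolds of positive sectional curvature}, Acta Math. \textbf{191} (2003), 259--297.

\end{thebibliography}

\end{document}
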